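\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\usepackage{lmodern}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dSch}{\mathrm{dSch}}
\newcommand{\dAff}{\mathrm{dAff}}
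\newcommand{\CAlg}{\mathrm{CAlg}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Simplicial localization of differential graded schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over a field of characteristic zero, the simplicial localization of the
quasi-compact separated dg schemes of Ciocan-Fontanine and Kapranov is the whole
$\infty$-category of quasi-compact separated derived schemes. This settles, for such schemes,
the comparison problem raised by To\"en and Vezzosi. It implies that every quasi-compact
separated derived scheme is a closed subscheme of an ordinary scheme. The result holds more
generally for schemes with affine diagonal, and we give versions for dg schemes of finite type
and for dg manifolds.

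\textit{AMS} : 14A30 ; 18N60 ; 18N40 ; 16E45.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Differential graded schemes (dg schemes) were introduced by Ciocan-Fontanine and Kapranov
\cite{CK1}, after a suggestion of Kontsevich \cite{Kon}, as a framework for derived moduli
spaces. A dg scheme is an ordinary scheme $Y$, called the ambient scheme, together with a
quasi-coherent sheaf of commutative dg algebras whose degree zero part is $\cO_Y$. One studies
these objects up to quasi-isomorphism. The derived Quot and Hilbert schemes were first built in
this language \cite{CK1,CK2}. The derived schemes of To\"en--Vezzosi \cite{TV2} and Lurie
\cite{SAG} have no ambient scheme, and their affine pieces are glued only up to coherent homotopy.
Every dg scheme determines a derived scheme, by a functor $\Theta$ which inverts
quasi-isomorphisms. This functor goes back to \cite{TV1}, where its full faithfulness is left open.

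Because of the ambient scheme, $\Theta$ is commonly regarded as being far from an equivalence
(see the discussion in \cite{Toe}). A morphism of dg schemes must be defined on the ambient
schemes, and a morphism of derived schemes has no reason to extend to them. Moreover, a derived
scheme can come from a dg scheme only if it embeds in an ordinary scheme, and a priori such
embeddings exist only locally. Since a derived scheme is an infinite tower of infinitesimal
extensions of its truncation, asking for a global embedding resembles asking for the algebraization
of a formal scheme. We show that neither difficulty is an obstruction.

\medskip

\noindent
\textit{The main result.}
We fix a field $k$ of characteristic zero. A scheme is semi-separated if its diagonal is affine;
separated schemes are semi-separated. The simplicial localization \cite{DK1} of a category of
dg schemes is always taken at the quasi-isomorphisms, and we view it as an $\infty$-category.

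\begin{thm}\label{main}
The functor $\Theta$ induces the following equivalences of $\infty$-categories.

(1) The simplicial localization of quasi-compact semi-separated dg schemes is equivalent to the
$\infty$-category of all quasi-compact semi-separated derived schemes. The same holds with
``separated'' in place of ``semi-separated''.

(2) The simplicial localization of separated dg schemes of finite type is equivalent to the
$\infty$-category of all separated derived schemes almost of finite type.

(3) The simplicial localization of dg manifolds is equivalent to the $\infty$-category of those
derived schemes almost of finite type which admit a closed immersion into a smooth separated scheme
of finite type. The same holds for quasi-projective dg manifolds and smooth quasi-projective schemes.
\end{thm}

In particular the derived categories of dg schemes and of dg manifolds considered in \cite{CK1}
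have, under these hypotheses, the same morphisms as the homotopy category of derived schemes.
We make no claim about dg schemes which are not quasi-compact or not semi-separated.
Essential surjectivity in (1) and (2) rests on an embedding theorem, which needs no boundedness or
coherence assumption on the higher homotopy sheaves.

\begin{thm}\label{embed}
Let $X$ be a quasi-compact semi-separated derived scheme over $k$. There is an affine morphism
$X\to Y$ to an ordinary semi-separated scheme of finite type, which is separated if $X$ is.
If the truncation of $X$ is of finite type, this morphism can be chosen to be a closed immersion
and a homeomorphism.
\end{thm}

Zigzags of quasi-isomorphisms change the ambient scheme, and we have no model structure on dg
schemes with which to compute them. Yalin met a similar difficulty with algebras over a prop
\cite{Yal}. His idea was to avoid mapping spaces altogether: one proves a statement about
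classification spaces that remains valid in categories of diagrams, and applies it to diagrams
of shape $[n]$ to compare Rezk's classification diagrams level by level. We follow this strategy.
It suits the present problem because the choices needed to present a derived scheme as a dg scheme
(an ambient scheme, an affine cover, a resolution) can be made compatibly along any finite diagram.

\medskip

\noindent
\textit{Relation with the previous works.}
The comparison has two sides, one about morphisms and one about objects.
For affine dg schemes, the statement on morphisms is the homotopy theory of commutative dg algebras.
Beyond this case, the usual response has been to change the definition. Behrend glued affine dg
schemes in a $2$-category \cite{Beh}, and Pridham described derived schemes by presheaves of dg
algebras in which only the homology is quasi-coherent \cite{Pri}. The closest result to ours is
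Carchedi's theorem \cite{Car}, which identifies the localization of the $C^\infty$ dg manifolds of
Behrend, Liao and Xu \cite{BLX} with derived $C^\infty$ manifolds. In that setting partitions of
unity are available and manifolds are affine. To our knowledge, full faithfulness was not known in
algebraic geometry even for quasi-projective dg manifolds.

As for objects, it is folklore that a derived scheme embedded in a smooth quasi-projective scheme
comes from a dg scheme. Annala constructed derived schemes with projective truncation and no
nontrivial line bundle \cite{Ann}, so such embeddings do not always exist. Theorem \ref{embed}
shows that an embedding does exist once the ambient scheme is allowed to be non-reduced and
non-projective.

Several tools below are borrowed. The resolutions of Step 1 are those of \cite{CK1}, and Step 2 uses
the classical device of comparing two embeddings through their product. Step 3 is a multiplicative
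form of the \v{C}ech argument of B\"okstedt and Neeman \cite{BN}, based on the Thom--Sullivan
functor \cite{Nav}. Section 4 uses pushouts along thickenings \cite{Fer,GR}, and the annihilator
argument which shows that Koszul homology over a noetherian ring is pro-zero.

\medskip

\noindent
\textit{Organization of the paper.}
Section 2 fixes definitions and states the results we quote. Section 3 proves, in three steps, that
$\Theta$ is fully faithful, and describes its image in terms of ambient schemes. Section 4 constructs
ambient schemes and completes the proof of Theorem \ref{main}.

\section{Recollections on dg schemes, derived schemes and classification diagrams}

All schemes and products are over $k$, and complexes are graded homologically. A cdga is a
commutative dg $k$-algebra concentrated in degrees $\geq0$; we say ``unbounded cdga'' when negative
degrees are allowed. A quasi-coherent cdga on a scheme $Y$ is a sheaf of cdgas over $\cO_Y$ whose
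components are quasi-coherent. A scheme is semi-separated exactly when the intersection of any two
affine open subsets is affine. Any morphism from an affine scheme to a semi-separated scheme is affine.

\begin{defn}[\cite{CK1}, Section 2]\label{dgsch}
A \emph{dg scheme} $(Y,\cA)$ is a scheme $Y$ with a quasi-coherent cdga $\cA$ such that
$\cA_0=\cO_Y$. A morphism $(Y,\cA)\to(Y',\cA')$ consists of a morphism $f:Y\to Y'$ and a morphism
$f^*\cA'\to\cA$ of cdgas over $\cO_Y$. It is a \emph{quasi-isomorphism} if it induces an isomorphism
$\Spec H_0\cA\to\Spec H_0\cA'$ and isomorphisms between the homology sheaves on these schemes.

A dg scheme is quasi-compact, separated, semi-separated or quasi-projective if $Y$ is. It is
\emph{of finite type} if $Y$ is of finite type and every $\cA_n$ is coherent. A morphism between
dg schemes of finite type is \emph{smooth} if $f$ is smooth and, locally on $Y$, the graded algebra
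$\cA$ is free graded commutative over $f^*\cA'$ on finitely many generators in each positive degree.
A \emph{dg manifold} is a separated dg scheme of finite type which is smooth over $\Spec k$.
\end{defn}

Let $\CAlg$ be the localization of cdgas at the quasi-isomorphisms, and put $\dAff=\CAlg^{op}$.
A derived scheme is a topological space with a sheaf of objects of $\CAlg$ which is locally of the
form $\Spec A$. We write $\dSch$ for the $\infty$-category of derived schemes, and
$t_0X=(|X|,\pi_0\cO_X)$ for the truncation of $X$. Quasi-compactness, separatedness and
semi-separatedness of derived schemes are defined on truncations, and so are affine morphisms and
closed immersions. We call $X$ \emph{almost of finite type} if $t_0X$ is of finite type and all the
sheaves $\pi_n\cO_X$ are coherent. We use the following standard facts \cite{TV2,Toe,SAG}.

\smallskip

(D1) Ordinary schemes and $\dAff$ are full subcategories of $\dSch$, and $X$ is affine if and only if
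$t_0X$ is. Since $k$ is a field, products of ordinary schemes are products in $\dSch$.

(D2) The functor of points embeds $\dSch$ in the $\infty$-topos $\cX$ of Zariski sheaves on $\dAff$,
and preserves finite limits. A scheme with a finite open cover is the colimit in $\cX$ of the
intersections of the members of the cover. A sheaf over a scheme $Y$ is a derived scheme affine over $Y$
if and only if its pullbacks to the members of an affine open cover are in $\dAff$.

\smallskip

The derived scheme $\Theta(Y,\cA)$ is the closed subset $|\Spec H_0\cA|$ of $Y$ with the restriction
of the sheaf $\cA$. A morphism is a quasi-isomorphism if and only if $\Theta$ sends it to an
equivalence. We have $\Theta(Y,\cO_Y)=Y$, and $\Theta(Y,\cA)\simeq\Spec\cA(Y)$ naturally when $Y$ is affine.

\medskip

For an $\infty$-category $\cR$, we write $\cR^{\simeq}$ for its maximal $\infty$-groupoid, $|\cR|$ for
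its classifying space and $\cR^J$ for $\Fun(J,\cR)$. If $\cR$ has a subcategory $w\cR$ of weak
equivalences, then $w\cR^J$ denotes the subcategory of $\cR^J$ formed by the objectwise weak equivalences.

\begin{defn}[\cite{Rez}]
The \emph{classification space} of $(\cR,w\cR)$ is $|w\cR|$. Its \emph{classification diagram} is the
simplicial space $[n]\mapsto|w\cR^{[n]}|$.
\end{defn}

\begin{thm}[Mazel-Gee \cite{MG}; Barwick--Kan \cite{BK} for ordinary categories]\label{rezk}
Let $F:\cR\to\cC$ be a functor of $\infty$-categories which inverts $w\cR$. If
$|w\cR^{[n]}|\to(\cC^{[n]})^{\simeq}$ is an equivalence for every $n\geq0$, then $F$ exhibits $\cC$ as
the localization of $\cR$ at $w\cR$.
\end{thm}

Indeed, it is proved in \cite{MG} that the complete Segal space generated by the classification diagram
is that of the localization.

\begin{rem}\label{fibres}
A functor $\cR\to B$ to an $\infty$-groupoid is classified by a $B$-indexed family of
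$\infty$-categories $\cR_b$, and the fiber of $|\cR|\to B$ over $b$ is $|\cR_b|$. Equivalences of
classifying spaces over $B$ can therefore be checked fiber by fiber. Compare the key lemma of \cite{Hin}.
\end{rem}

\begin{prop}\label{model}
Let $P$ be a finite poset and $\cO$ a $P^{op}$-diagram of cdgas. Let $\cM$ be the category of
$P^{op}$-diagrams of cdgas under $\cO$, with the objectwise quasi-isomorphisms. Then
$|w\cM|\to(\Fun(P^{op},\CAlg)_{\cO/})^{\simeq}$ is an equivalence.
\end{prop}

\begin{proof}
Cdgas form a left proper combinatorial model category. So do their $P^{op}$-diagrams, with the injective
model structure \cite[A.2.8]{HTT}, and the localization of this diagram category is
$\Fun(P^{op},\CAlg)$ \cite[1.3.4.25]{HA}. Localization commutes with passing to objects under a cofibrant
object \cite[7.6.13]{Cis}, hence under any object by left properness. Finally, the classification space of
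a model category is the maximal $\infty$-groupoid of its localization (\cite{DK2}, \cite[Section 7.6]{Cis}).
\end{proof}

\section{Simplicial localization of dg schemes}

It is convenient to drop the condition in degree zero. A \emph{pair} $(Y,\cA)$ is a scheme $Y$ with any
quasi-coherent cdga $\cA$. Morphisms of pairs are defined as in Definition \ref{dgsch}. Since the
differential of $\cA$ is $\cA_0$-linear, a pair determines a dg scheme
\[
R(Y,\cA)=(\Spec_Y\cA_0,\cA).
\]
We extend $\Theta$ to pairs as $\Theta R$, and we call a morphism of pairs a \emph{weak equivalence} if
$\Theta$ inverts it.

\begin{lem}\label{pairs}
(1) There is a natural weak equivalence $R(Y,\cA)\to(Y,\cA)$, which is an isomorphism on dg schemes.

(2) The natural morphism $(Y,\cA)\to(Y,\cO_Y)$ induces an affine morphism $\Theta(Y,\cA)\to Y$. For an
affine open $U\subset Y$, the canonical map
\[
\Spec\cA(U)\simeq\Theta(U,\cA|_U)\longrightarrow\Theta(Y,\cA)\times_YU
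\]
is an equivalence.
\end{lem}

\begin{proof}
The map in (1) is given by the projection $\Spec_Y\cA_0\to Y$, and $R$ turns it into an isomorphism.
In (2), both sides are the open part of $\Theta(Y,\cA)$ lying over $U$.
\end{proof}

We treat three cases together. In each of them we specify a class $\cK$ of ambient schemes, a class $\cG$
of affine morphisms from derived schemes to members of $\cK$, and a category $\cD$ of dg schemes.

\smallskip

(A) $\cK$ is the class of quasi-compact semi-separated schemes, or that of quasi-compact separated
schemes. The class $\cG$ contains all affine morphisms with target in $\cK$, and $\cD$ contains all dg
schemes with ambient scheme in $\cK$.

(B) $\cK$ is the class of separated schemes of finite type. The class $\cG$ consists of the closed
immersions $X\to Y$ with $Y\in\cK$ and $X$ almost of finite type, and $\cD$ is the category of separated
dg schemes of finite type.

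(C) $\cK$ is the class of smooth separated schemes of finite type, or that of smooth quasi-projective
schemes. The class $\cG$ is defined as in (B), and $\cD$ is the category of dg manifolds with ambient
scheme in $\cK$.

\smallskip

We regard $\cG$ as a full subcategory of $\dSch^{[1]}$. Its weak equivalences are the morphisms which are
equivalences on sources. Let $\dSch_{\cG}\subset\dSch$ be the full subcategory of sources of objects
of $\cG$, and let $\cP$ be the category of pairs such that $\Theta(Y,\cA)\to Y$ is in $\cG$. Then $\Theta$
factors as
\[
\cD\longrightarrow\cP\longrightarrow\cG\longrightarrow\dSch_{\cG}.
\]
The following theorem contains part (3) of Theorem \ref{main}, and the full faithfulness in parts (1) and (2).

\begin{thm}\label{general}
In each of the cases (A), (B) and (C), and for every finite poset $J$, the functor $\Theta$ induces an equivalence
\[
|w\cD^J|\stackrel{\sim}{\longrightarrow}(\dSch_{\cG}^J)^{\simeq}.
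\]
Consequently $\dSch_{\cG}$ is the simplicial localization of $\cD$.
\end{thm}

The second assertion follows from the first, with $J=[n]$, by Theorem \ref{rezk}. For the first we show that
the three maps
\begin{equation}\label{chain}
|w\cD^J|\longrightarrow|w\cP^J|\longrightarrow|w\cG^J|\longrightarrow(\dSch_{\cG}^J)^{\simeq}
\end{equation}
are equivalences. Steps 1 and 2 deal with the outer maps, and Step 3 with the middle one.

\textbf{Set theoretic convention.} Schemes and algebras are small with respect to a fixed universe.
Classifying spaces, localizations and the $\infty$-topos $\cX$ are formed in a larger one.

\subsection{Step 1. From dg schemes to pairs}

\begin{prop}\label{step1}
The map $|w\cD^J|\to|w\cP^J|$ is an equivalence.
\end{prop}

In case (A), a scheme affine over a member of $\cK$ is in $\cK$. Hence $R$ maps $\cP$ to $\cD$, and it
gives a homotopy inverse by Lemma \ref{pairs}(1).

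For the rest of this step we are in case (B) or (C). By a \emph{fibration} we mean any morphism of $\cD$ in
case (B), and a smooth morphism of $\cD$ in case (C). Fiber products of pairs exist: one takes the fiber
product of the schemes and the tensor product of the pulled back algebras. Fibrations are stable under
composition and under base change along morphisms of $\cD$, and every object of $\cD$ maps to $\Spec k$ by a
fibration.

\begin{lem}\label{factor}
Every morphism $(Y,\cA)\to(Y',\cA')$ from an object of $\cP$ to an object of $\cD$ factors as a weak
equivalence followed by a fibration.
\end{lem}

\begin{proof}
Put $Z=Y\times Y'$, and let $g:Y\to Z$ be the graph, which is a closed immersion. The cdga $\cC=g_*\cA$
has coherent homology, and $\cO_Z\to H_0\cC$ is surjective. Let $\cB^{(0)}$ be the pullback of $\cA'$ to $Z$.
We extend the given map $\cB^{(0)}\to\cC$ to maps $\phi:\cB^{(m)}\to\cC$ such that $\cB^{(m)}$ has coherent
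components, $\cB^{(m)}_0=\cO_Z$, and the cone of $\phi$ has no homology in degrees $\leq m$. These
conditions hold for $m=0$.

Suppose that $\cB^{(m)}$ is constructed. A cycle of degree $m+1$ in the cone is a section $(b,c)$ of
$\cB^{(m)}_m\oplus\cC_{m+1}$ with $db=0$ and $dc=\phi(b)$. These cycles form a quasi-coherent sheaf, and the
homology of the cone is coherent. So there are a coherent sheaf $\cV$ and a map $v\mapsto(b(v),c(v))$ from
$\cV$ to the cycles which surjects onto the homology in degree $m+1$. In case (C) we take $\cV$ locally free.
This is possible because every coherent sheaf on a smooth separated scheme of finite type is a quotient of a
vector bundle \cite[Exercise III.6.8]{Har}. Place $\cV$ in degree $m+1$ and set
\[
\cB^{(m+1)}=\cB^{(m)}\otimes_{\cO_Z}\Sym_{\cO_Z}(\cV),\qquad dv=b(v),\qquad\phi(v)=c(v).
\]
The cone is unchanged in degrees $\leq m+1$. In degree $m+2$ it gains the summand $\cV$, whose boundaries
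kill the homology in degree $m+1$.

The sequence $\cB^{(m)}$ is eventually constant in each degree. Its union $\cB$ maps to $\cC$ by a
quasi-isomorphism, and $(Y,\cA)\to(Z,\cB)\to(Y',\cA')$ is the required factorization.
\end{proof}

\begin{lem}\label{resolve}
Every diagram $E$ in $\cP$ indexed by a finite poset admits an objectwise weak equivalence $E\to M$ to a
diagram in $\cD$.
\end{lem}

\begin{proof}
We define $M_\alpha$ by descending induction on $\alpha$, so that $M_\alpha\to\lim_{\beta>\alpha}M_\beta$ is
a fibration. The limit of $M$ over an upward closed set $H$ on which it is already defined belongs to $\cD$.
Indeed, if $\gamma$ is minimal in $H$, then $\lim_HM\to\lim_{H\setminus\{\gamma\}}M$ is a base change of the
fibration $M_\gamma\to\lim_{\beta>\gamma}M_\beta$, and we conclude by induction on the size of $H$. We may
therefore obtain $M_\alpha$ by applying Lemma \ref{factor} to $E_\alpha\to\lim_{\beta>\alpha}M_\beta$.
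\end{proof}

\begin{proof}[Proof of Proposition \ref{step1}]
By Quillen's Theorem A \cite{Qui}, it is enough to show that for each $E\in\cP^J$ the category of weak
equivalences $E\to M$, with $M\in\cD^J$, is weakly contractible. It is nonempty by Lemma \ref{resolve}.
Every homotopy class of maps from a sphere to its nerve is represented by a functor from a finite poset $H$.
Such a functor is a diagram $(M_h)_{h\in H}$ with a cone from $E$, that is, a diagram in $\cP$ indexed by
$H^{\triangleleft}\times J$, where $H^{\triangleleft}$ is $H$ with a least element added.
Lemma \ref{resolve} maps it by a weak equivalence to a diagram in $\cD$, with values $M'_h$ on $H$ and $E'$ at
the cone point. We obtain natural maps
\[
M_h\longrightarrow M'_h\longleftarrow E'
\]
under $E$, which are weak equivalences by the two out of three property. So the functor is homotopic to a
constant one.
\end{proof}

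\subsection{Step 2. From ambient schemes to derived schemes}

In all three cases $\cK$ is closed under products, and $\cG$ has the following property:

\smallskip

$(*)$ if $X\to Y$ is in $\cG$ and $X\to Y'$ is any morphism with $Y'\in\cK$, then $X\to Y\times Y'$ is in $\cG$.

\smallskip

\noindent
Indeed, this morphism is the composite $X\to X\times Y'\to Y\times Y'$. The first map is a base change of the
diagonal of $Y'$, and the second is a base change of $X\to Y$. Both are affine in case (A), and both are closed
immersions in cases (B) and (C).

\begin{prop}\label{step2}
The map $|w\cG^J|\to(\dSch_{\cG}^J)^{\simeq}$ is an equivalence.
\end{prop}

\begin{proof}
By Remark \ref{fibres}, we must show that the fiber of $w\cG^J$ over a diagram $X$ is weakly contractible.
This fiber is the full subcategory of $(\dSch^J)_{X/}$ formed by the maps $X\to Y$ which are objectwise in $\cG$.

Choose for each $l\in J$ a morphism $X_l\to T_l$ in $\cG$, and put $Y_j=\prod_{l\geq j}T_l$, with the
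projections as transition maps. The functor $(T_l)\mapsto Y$ is right adjoint to the restriction to the set of
objects of $J$, so the chosen morphisms define a map $X\to Y$. It is objectwise in $\cG$ by $(*)$. Thus the fiber
is nonempty.

By $(*)$ again, the fiber has binary products. For a fixed object $y$, the projections
$x\leftarrow x\times y\to y$ then connect its identity functor to a constant functor.
\end{proof}

\subsection{Step 3. Comparison of classification diagrams}

Let $v\cP\subset w\cP$ be the subcategory of morphisms inverted by $\cP\to\cG$. These are the morphisms
$(Y,\cA)\to(Y',\cA')$ such that $f:Y\to Y'$ is an isomorphism and $f^*\cA'\to\cA$ is a quasi-isomorphism.

\begin{thm}\label{step3}
For every finite poset $J$, the map $|v\cP^J|\to(\cG^J)^{\simeq}$ is an equivalence.
\end{thm}

Let us first deduce Theorem \ref{general}. Apply Theorem \ref{step3} to the poset $J\times[n]$, and keep only
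the diagrams whose maps in the direction of $[n]$ are weak equivalences. This condition selects corresponding
unions of components on the two sides. It follows that the classification diagram of the category $w\cP^J$,
relative to its subcategory $v\cP^J$, is levelwise equivalent to $[n]\mapsto\Fun([n],w\cG^J)^{\simeq}$.
By Theorem \ref{rezk}, the functor $w\cP^J\to w\cG^J$ is a localization. In particular it induces an equivalence
of classifying spaces. With Propositions \ref{step1} and \ref{step2}, this shows that all the maps in
\eqref{chain} are equivalences, and Theorem \ref{general} follows.

\medskip

To prove Theorem \ref{step3}, we fix a diagram $Y:J\to\cK$, with transition maps $f_{jl}:Y_j\to Y_l$, and
describe both sides over $Y$ by means of affine covers.

Choose for each $l$ a finite affine open cover $(U'_a)_{a\in I'_l}$ of $Y_l$, with $I'_l$ nonempty. Put
$I_j=\prod_{l\geq j}I'_l$, and let $r_{jl}:I_j\to I_l$ be the projection. For $a=(a_l)\in I_j$, set
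\[
U_a=\bigcap_{l\geq j}f_{jl}^{-1}(U'_{a_l})\subset Y_j .
\]
Each $U'_{a_j}\cap f_{jl}^{-1}(U'_{a_l})$ is affine because $Y_l$ is semi-separated, so $U_a$ is affine because
$Y_j$ is semi-separated. The $U_a$ cover $Y_j$, and $f_{jl}(U_a)\subset U_{r_{jl}(a)}$. For a nonempty subset
$S\subset I_j$, let $U_S$ be the affine scheme $\bigcap_{a\in S}U_a$.

Let $P$ be the set of all such $(j,S)$, ordered by
\[
(j,S)\leq(l,T)\quad\text{if}\quad j\leq l\ \text{ and }\ T\subset r_{jl}(S).
\]
Then $(j,S)\mapsto U_S$ is a diagram $U:P\to\dAff$. The projection $q:P\to J$ is a cocartesian fibration,
whose fibers we denote by $P_j$. Let $\cO$ be the diagram of rings $(j,S)\mapsto\cO(U_S)$, and let $\cM$ be as
in Proposition \ref{model}. We call $B\in\cM$ \emph{cartesian} if
\[
B_{j,S}\otimes_{\cO(U_S)}\cO(U_{S'})\longrightarrow B_{j,S'}
\]
is a quasi-isomorphism whenever $S\subset S'\subset I_j$. No condition relates different values of $j$. The
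tensor product here is a derived one, since open immersions are flat. Let $\cM^{c}\subset\cM$ be the full
subcategory of cartesian objects.

Let $\cQ$ be the category of families $(\cA^j)$, where $\cA^j$ is a quasi-coherent cdga on $Y_j$, equipped with
transitive maps $f_{jl}^*\cA^l\to\cA^j$. Its weak equivalences are the quasi-isomorphisms. Taking sections on
the $U_S$ defines a functor $\rho:\cQ\to\cM^c$.

\begin{prop}\label{cech}
The functor $\rho$ induces an equivalence $|w\cQ|\to|w\cM^c|$.
\end{prop}

The inverse is given by the Thom--Sullivan construction \cite{Nav}, which we recall. For a nonempty finite set
$S$, let $\Omega(\Delta^S)$ be the algebra of polynomial differential forms on the simplex with vertex set $S$,
placed in degrees $\leq0$. Let $I$ be a nonempty finite set, and let $F$ be a functor to complexes from the poset
of nonempty subsets of $I$, ordered by inclusion. We define
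\[
\Tot_IF\subset\prod_{S}\Omega(\Delta^S)\otimes F(S)
\]
as the complex of families $(\omega_S)$ such that $\omega_S$ and $\omega_{S'}$ have the same image in
$\Omega(\Delta^S)\otimes F(S')$ whenever $S\subset S'$. This is a finite limit, so it commutes with flat base
change. If $F$ takes values in cdgas, then $\Tot_IF$ is an unbounded cdga. A compatible family of maps
$C\to F(S)$ gives a map $C\to\Tot_IF$, by using constant forms.

\begin{lem}\label{tot}
(1) The functor $\Tot_I$ preserves objectwise quasi-isomorphisms.

(2) If $a\in I$ is such that all the maps $F(S)\to F(S\cup\{a\})$ are isomorphisms, then the projection
$\Tot_IF\to F(\{a\})$ is a quasi-isomorphism.

(3) A map $r:I\to I'$ and natural maps $F'(r(S))\to F(S)$ induce a map $\Tot_{I'}F'\to\Tot_IF$. This is
compatible with composition, with products and with constant forms.
\end{lem}

\begin{proof}
Filter $\Tot_IF$ by the condition that $\omega_S=0$ for all $S$ of cardinality at most $p$. Polynomial forms on
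the boundary of a simplex extend to the simplex. Hence the graded pieces are sums of the complexes
$\Omega(\Delta^S,\partial\Delta^S)\otimes F(S)$, where the first factor denotes the forms vanishing on the
boundary. By the polynomial de Rham theorem \cite{BG}, integration is therefore a quasi-isomorphism from $\Tot_IF$
to the total complex of the alternating \v{C}ech complex of $F$. This proves (1).

In (2), the kernel of the projection of the \v{C}ech complex onto $F(\{a\})$ has a finite filtration whose
quotients are shifted cones of the maps $F(S)\to F(S\cup\{a\})$, for $a\notin S$. So it is acyclic.

In (3), the component indexed by $S$ is obtained by pulling back $\omega_{r(S)}$ along the affine map
$\Delta^S\to\Delta^{r(S)}$ and applying $F'(r(S))\to F(S)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cech}]
Let $B\in\cM^c$. For an affine open $V\subset Y_j$, put
\[
\cT^j(V)=\Tot_{I_j}\Big(S\mapsto B_{j,S}\otimes_{\cO(U_S)}\cO(U_S\cap V)\Big).
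\]
The schemes $U_S\cap V$ are affine and $\Tot$ commutes with flat base change. So $\cT^j$ is an unbounded
quasi-coherent cdga on $Y_j$. If $V'\subset Y_l$ is an affine open containing $f_{jl}(V)$, then $U_S\cap V$ maps to
$U_{r_{jl}(S)}\cap V'$, and Lemma \ref{tot}(3) gives a map $\cT^l(V')\to\cT^j(V)$. These maps define transitive
morphisms $f_{jl}^*\cT^l\to\cT^j$.

Let $\tau_{\geq0}$ be the truncation which keeps the positive degrees and the cycles of degree zero. It is a
subalgebra, and it preserves quasi-coherence. We set $\sigma(B)=(\tau_{\geq0}\cT^j)_j$. By Lemma \ref{tot}(1), this
defines a functor $\sigma:\cM^c\to\cQ$ which preserves weak equivalences.

To compare $\rho\sigma$ with the identity, define
\[
B'_{j,T}=\Tot_{I_j}\big(S\mapsto B_{j,S\cup T}\big).
\]
If $(j,T)\leq(l,T')$, then $(j,S\cup T)\leq(l,r_{jl}(S)\cup T')$ for every $S$. So $B'$ is a $P^{op}$-diagram by
Lemma \ref{tot}(3), and we have maps of diagrams under $\cO$, natural in $B$,
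\begin{equation}\label{zigzag}
\cT^j(U_T)\longrightarrow B'_{j,T}\longleftarrow B_{j,T}.
\end{equation}
The left map is a quasi-isomorphism by Lemma \ref{tot}(1), because $B$ is cartesian. The right map is given by
constant forms. For $a\in T$ it is a section of the projection of Lemma \ref{tot}(2), so it is also a
quasi-isomorphism. Applying $\tau_{\geq0}$, we get a natural zigzag of weak equivalences between $\rho\sigma(B)$ and $B$.

Finally, for $\cA\in\cQ$, constant forms give a natural map $\cA\to\sigma\rho(\cA)$. On $U_T$, its composite with
the left map of \eqref{zigzag} is the right map of \eqref{zigzag}, for $B=\rho(\cA)$. So it is a quasi-isomorphism on
each member of a cover, hence a weak equivalence.
\end{proof}

The corresponding statement for derived schemes is a form of descent.

\begin{prop}\label{descent}
The functor $\Phi$ sending $X\to Y$ to $(j,S)\mapsto X_j\times_{Y_j}U_S$ is an equivalence from the
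$\infty$-category of objectwise affine morphisms $X\to Y$ in $\dSch^J$ to the full subcategory of
$(\dAff^P)_{/U}$ formed by the maps $Z\to U$ whose restriction to each $P_j$ is a cartesian natural transformation.
\end{prop}

\begin{proof}
The same formula defines a functor $\Phi:(\cX^J)_{/Y}\to(\cX^P)_{/U}$. Its left adjoint is given by left Kan
extension along $q$. Since $q$ is a cocartesian fibration, this adjoint sends $Z$ to $j\mapsto\colim_{P_j}Z$.
The unit and the counit can thus be examined for each $j$ separately.

By (D2) we have $\colim_{P_j}U\simeq Y_j$. Descent in an $\infty$-topos \cite[6.1.3.9]{HTT} says that pullback
identifies $\cX_{/Y_j}$ with the cartesian transformations to $U|_{P_j}$, the inverse being the colimit. So the
counit is always an equivalence, and the unit is an equivalence exactly at those $Z$ which are cartesian over every
$P_j$. By (D2), objectwise affine morphisms correspond to diagrams $Z$ with values in $\dAff$.
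\end{proof}

\begin{proof}[Proof of Theorem \ref{step3}]
Both $v\cP^J$ and $(\cG^J)^{\simeq}$ map to the groupoid $(\cK^J)^{\simeq}$. By Remark \ref{fibres}, it suffices to
compare their fibers over the diagram $Y$.

Let $\mathcal{F}$ be the space of objectwise affine morphisms $X\to Y$. Applying $\Theta$ gives a map
$|w\cQ^{op}|\to\mathcal{F}$. By Lemma \ref{pairs}(2), its composite with $\Phi$ is induced by $\Spec\circ\rho$.
This identification is natural, since it comes from applying $\Theta$ to strictly commutative squares of pairs.
Now $\rho$ is an equivalence on classification spaces by Proposition \ref{cech}. Being cartesian is invariant under
weak equivalence, so Proposition \ref{model} identifies $|w(\cM^c)^{op}|$ with the space of objects in the target of
Proposition \ref{descent}. Hence $|w\cQ^{op}|\to\mathcal{F}$ is an equivalence.

The fiber of $(\cG^J)^{\simeq}$ over $Y$ is the union of the components of $\mathcal{F}$ on which every
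$X_j\to Y_j$ is in $\cG$. The fiber of $v\cP^J$ is the preimage of this union in $w\cQ^{op}$. The theorem follows.
\end{proof}

\section{Ambient schemes of derived schemes}

It remains to identify $\dSch_{\cG}$ in cases (A) and (B), that is, to prove Theorem \ref{embed}. A
\emph{thickening} is a closed immersion of derived schemes which is a homeomorphism. We will remove the higher
homotopy sheaves over one affine open at a time, by passing to a thickening. The key point is that each such
modification preserves the locus where the scheme is already ordinary.

We need two classical facts. First, the source and the target of a thickening have the same affine open subsets
\cite[Tag 06AD]{Sta}; so one is semi-separated if and only if the other is, and the same holds for separatedness.
Second, a quasi-compact semi-separated scheme is a cofiltered limit, with affine transition maps, of semi-separated
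schemes of finite type over $k$, and these can be taken separated if the scheme is separated
\cite[C.6, C.7, C.9]{TT}.

\begin{lem}\label{affine}
Let $A$ be a cdga such that the reduced ring $(H_0A)_{\mathrm{red}}$ is finitely generated over $k$. Then there is a
thickening $\Spec A\to\Spec B$, where $B$ is an ordinary $k$-algebra.
\end{lem}

\begin{proof}
We first prove the following claim. Let $R$ be a noetherian $k$-algebra, let $u:R\to A$ be a morphism in $\CAlg$, and
let $f\in R$ be an element which vanishes in $H_0A$. Then $u$ factors through $R/f^N$ for some $N$.

The Koszul algebra $K=R[e]$, with $e$ of degree $1$ and $de=f$, is the homotopy pushout of $R\leftarrow k[t]\to k$,
where $t\mapsto f$ and $t\mapsto0$. Homotopy classes of maps $k[t]\to A$ are the elements of $H_0A$, so $u$ factors
through $R\to K$. Choose $N\geq1$ such that $f^{N-1}$ and $f^N$ have the same annihilator. Let $C$ be the cdga with $R$
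in degree $0$, the ideal $f^NR$ in degree $1$, and the inclusion as differential. The formula
$f^Nb\mapsto f^{N-1}b\,e$ is well defined by the choice of $N$, and it gives a morphism of cdgas $C\to K$ under $R$.
Since $C\to R/f^N$ is a quasi-isomorphism under $R$, the claim follows.

Now choose a morphism $R=k[x_1,\dots,x_m]\to A$ which surjects onto $(H_0A)_{\mathrm{red}}$. Take generators of the
kernel of this surjection, and replace them by powers $f_1,\dots,f_s$ which vanish in $H_0A$. Applying the claim $s$
times gives a morphism
\[
R'=R/(f_1^{N_1},\dots,f_s^{N_s})\longrightarrow A
\]
which induces an isomorphism $R'_{\mathrm{red}}\cong(H_0A)_{\mathrm{red}}$. For each nilpotent element $z\in H_0A$, the
claim also gives a morphism $k[t_z]/t_z^{N_z}\to A$ sending $t_z$ to $z$. Put
\[
B=R'\otimes\bigotimes_z k[t_z]/t_z^{N_z}.
\]
As $k$ is a field, this ordinary algebra is the coproduct of its factors in $\CAlg$, so it maps to $A$. The image of $B$
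in $H_0A$ contains the nilradical and surjects onto $(H_0A)_{\mathrm{red}}$. Hence $B\to H_0A$ is surjective. It is an
isomorphism on reduced rings because $B_{\mathrm{red}}=R'_{\mathrm{red}}$.
\end{proof}

\begin{lem}\label{pushout}
Let $Z\to Z'$ be a thickening and $f:Z\to X$ an affine morphism. Identify $|Z|$ with $|Z'|$. Then
\[
X'=\big(|X|,\ \cO_X\times_{f_*\cO_Z}f_*\cO_{Z'}\big)
\]
is a derived scheme, $X\to X'$ is a thickening, and the natural morphism $Z'\to X'$ is affine.
\end{lem}

\begin{proof}
Let $V=\Spec A$ be an affine open of $X$. Its preimage is affine in $Z$, hence in $Z'$; let $C$ and $C'$ be the
corresponding algebras. The map $C'\to C$ is surjective on $H_0$. So the homotopy fiber product $A'=A\times_CC'$,
computed in unbounded complexes, has no negative homology, and $H_0A'\to H_0A$ is surjective. Since localization is
exact, we have for every $g\in H_0A'$
\begin{equation}\label{loc}
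A'[g^{-1}]\simeq A[g^{-1}]\times_{C[g^{-1}]}C'[g^{-1}].
\end{equation}
If $g$ vanishes in $H_0A$, it vanishes in $H_0C$ and is nilpotent in $H_0C'$. Then \eqref{loc} is zero, so $g$ is
nilpotent. Thus $\Spec A\to\Spec A'$ is a thickening. Formula \eqref{loc} also shows that the structure sheaves of $X'$
and of $\Spec A'$ agree on the principal open subsets of $V$. Therefore $X'|_V\simeq\Spec A'$, and over this open set
$Z'\to X'$ is the morphism $\Spec C'\to\Spec A'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embed}]
Choose an affine morphism $t_0X\to T$ with $T$ semi-separated of finite type, and separated if $X$ is. If $t_0X$ is of
finite type, take $T=t_0X$. Apply Lemma \ref{pushout} to this morphism and to the thickening $t_0X\to X$. We obtain an
affine morphism $X\to X_0$ and a thickening $T\to X_0$. When $T=t_0X$, we have $X_0=X$.

Let $V_1,\dots,V_m$ be an affine open cover of $T$. We construct thickenings
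\[
X_0\longrightarrow X_1\longrightarrow\cdots\longrightarrow X_m
\]
such that $X_s$ is an ordinary scheme over $V_1\cup\dots\cup V_s$. Suppose that $X_{s-1}$ is constructed, and let $Z$ be
its open part over $V_s$. Since $X_{s-1}$ is a thickening of $T$, the derived scheme $Z$ is affine, its reduction is of
finite type, and the inclusion $Z\to X_{s-1}$ is an affine morphism. Lemma \ref{affine} gives a thickening $Z\to Z'$ with
$Z'$ ordinary. Let $X_s$ be the result of applying Lemma \ref{pushout} to $Z\to Z'$ and $Z\to X_{s-1}$. For an affine open
$V$, we have
\[
\cO_{X_s}(V)=\cO_{X_{s-1}}(V)\times_{\cO_{X_{s-1}}(V\cap V_s)}\cO_{Z'}(V\cap V_s).
\]
If $V\subset V_s$, this is the ordinary ring $\cO_{Z'}(V)$. If $V\subset V_1\cup\dots\cup V_{s-1}$, the three terms are
ordinary rings and the map from the third to the second is surjective, so the homotopy fiber product is an ordinary ring.
This completes the induction.

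Thus $X_m$ is an ordinary scheme and a thickening of $T$, and $X\to X_m$ is affine. Write $X_m$ as a cofiltered limit of
semi-separated schemes $Y_\alpha$ of finite type with affine transition maps, all separated if $X$ is. Any of the
composites $X\to Y_\alpha$ proves the first assertion.

Suppose that $t_0X$ is of finite type, so that $X\to X_m$ is a thickening. Over each member of a finite affine cover of
some $Y_{\alpha_0}$, finitely many generators of the ring of $t_0X$ lift to $X_m$, hence to $Y_\alpha$ for $\alpha$ large
enough. For such an $\alpha$, the morphism $X\to Y_\alpha$ is a closed immersion. Let $Y$ be the scheme-theoretic image of
$X_m$ in $Y_\alpha$. Its underlying space is the closed image of $|X_m|=|X|$, so $X\to Y$ is a thickening.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In case (A), every object of $\dSch_{\cG}$ is quasi-compact and semi-separated (respectively separated), and the converse
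holds by Theorem \ref{embed}. In case (B), every object of $\dSch_{\cG}$ is separated and almost of finite type, and the
converse holds by the second assertion of Theorem \ref{embed}. In case (C), $\dSch_{\cG}$ is by definition the
$\infty$-category in part (3). We conclude by Theorem \ref{general}.
\end{proof}

Passing to homotopy categories, we obtain the comparison in the form in which it was first asked.

\begin{cor}
The categories obtained by inverting quasi-isomorphisms in quasi-projective dg manifolds, in dg manifolds, in separated dg
schemes of finite type, and in quasi-compact semi-separated dg schemes embed fully faithfully each in the next, and all of
them embed fully faithfully in the homotopy category of derived schemes.
\end{cor}

Taking connected components in Theorem \ref{general} gives a rectification statement.

\begin{cor}
Every homotopy coherent diagram of quasi-compact semi-separated derived schemes, indexed by a finite poset, is equivalent
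to the image under $\Theta$ of a strictly commutative diagram of quasi-compact semi-separated dg schemes. This diagram is
unique up to a zigzag of objectwise quasi-isomorphisms. In particular, every quasi-compact semi-separated derived scheme
admits a closed immersion into an ordinary scheme.
\end{cor}

For example, every morphism between the derived schemes associated with the Quot and Hilbert dg manifolds of
\cite{CK1,CK2} is represented by a zigzag of morphisms of dg manifolds. Two dg manifolds which present the same derived
moduli space are connected by quasi-isomorphisms of dg manifolds. At the other extreme, the derived schemes of \cite{Ann}
are not quasi-projective, but each of them embeds in an ordinary nilpotent thickening of its truncation and comes from a
dg scheme.

\end{document}
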